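\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=150mm,top=30mm,bottom=30mm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pt}{\partial}
\newcommand{\ld}{\lambda}
\newcommand{\vare}{\varepsilon}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mV}{\mathcal{V}}
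\newcommand{\mY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Soliton resolution for the cubic-quintic NLS with a generic
high-frequency perturbation of the dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long time behaviour of large, non-radial solutions of the 2D and 3D
cubic-quintic nonlinear Schr\"odinger equation. The nonlinearity is left unchanged, and a
smooth real Fourier multiplier is added to the Laplacian. Its symbol vanishes on an arbitrarily
large ball and is smaller than an arbitrary prescribed positive function. For a Baire generic
multiplier of this kind, we prove that every bounded solution resolves into decoupled travelling
solitons and a remainder which vanishes in $L^q$, $2<q<2^*$. The resolution holds along all
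sequences of times in 3D, and outside a set of times of density zero in 2D. When the quintic term
is defocusing, it applies to all initial data in $H^1$.
\end{abstract}

\section{Introduction and main results}
This paper is concerned with the cubic-quintic nonlinear Schr\"odinger equation (CQNLS)
\begin{equation}\label{NLS0}
i\pt_t u+\Delta u+F(u)=0\quad\text{in }\R\times\R^d,\qquad F(u)=\mu_1|u|^2u+\mu_2|u|^4u,
\end{equation}
a standard model of nonlinear optics and Bose--Einstein condensation. Throughout,
$d\in\{2,3\}$, $\mu_1\in\R\setminus\{0\}$ and $\mu_2\in\R$. In particular the cubic NLS is
included. A \emph{travelling wave} is a function $e^{i\omega t}S(x-vt)$ with $S\in H^1(\R^d)$,
$\omega\in\R$ and $v\in\R^d$. A \emph{soliton} is a travelling wave which solves the equation
under consideration.

Most of the large data theory for \eqref{NLS0} describes what happens below the first soliton.
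A model result is the following theorem of Luo, which builds on the variational analysis of
Soave \cite{Soave}. Here $Q$ is the ground state of the 2D cubic NLS.

\begin{theorem}[\cite{Luo}]\label{luo}
Let $d=2$ and $\mu_1=\mu_2=1$. Put
\[
\mathcal H(u)=\tfrac12\|\nabla u\|_2^2-\tfrac14\|u\|_4^4-\tfrac16\|u\|_6^6,\qquad
\mathcal K(u)=\|\nabla u\|_2^2-\tfrac12\|u\|_4^4-\tfrac23\|u\|_6^6.
\]
Suppose that $u_0\in H^1(\R^2)$ satisfies $\|u_0\|_2<\|Q\|_2$, $\mathcal K(u_0)>0$ and
\[
\mathcal H(u_0)<\inf\{\mathcal H(\phi):\|\phi\|_2=\|u_0\|_2,\ \mathcal K(\phi)=0\}.
\]
Then $u_0$ generates a global scattering solution of \eqref{NLS0}.
\end{theorem}

The infimum is attained by a soliton, so the threshold cannot be raised. For a defocusing
quintic term we refer to \cite{KOPV,CS,YZL}, and for the 3D focusing quintic equation without
symmetry to the recent work \cite{SuZhao}. Behind all these results stands the expectation that
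solitons are the only obstruction to decay, at every level of mass and energy. This is the
\emph{soliton resolution conjecture}: a bounded solution should split into solitons and a
decaying part.

For Schr\"odinger equations with power nonlinearities, such a statement is known in the
integrable 1D cubic case \cite{BJM}, and for radial solutions of the 3D cubic equation slightly
above the ground state \cite{NS}. For solutions of arbitrary size, Tao \cite{Tao} showed in
dimensions $d\geq5$ that the non-radiative part approaches a set which is compact up to
translations and finite superpositions. Recent results on scattering in space-time cones can be
found in \cite{Jia,HJW}. These theorems leave open whether the localized components are solitons:
they could be breathers, or have a more complicated time dependence. As breathers do exist for
exceptional equations, Komech \cite{Komech} has conjectured attraction to solitary waves for
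\emph{generic} Hamiltonian equations with a given symmetry group. This has been verified for
several models with a spatially localized nonlinearity, see \cite{KK,Komech}.

Our purpose is to prove such a generic statement for the CQNLS, keeping both its nonlinearity
and its translation invariance. We consider
\begin{equation}\label{NLS}
i\pt_t u+\Delta u-m(D)u+F(u)=0\quad\text{in }\R\times\R^d,
\end{equation}
where $m$ is a bounded real symbol. The equation is Hamiltonian, with dispersion relation
$p_m(\xi)=|\xi|^2+m(\xi)$. Fix any $N_0\geq1$ and any continuous $w:[0,\infty)\to(0,1]$, for
instance $w(r)=\vare e^{-r^2}$. Define
\begin{equation*}
\fM:=\Big\{m\in C^\infty(\R^d;\R):\ m=0\text{ on }\{|\xi|\leq N_0\},\ \ |m(\xi)|<w(|\xi|),\ \
\lim_{|\xi|\to\infty}\frac{m(\xi)}{w(|\xi|)}=0\Big\}.
\end{equation*}
Convergence in $\fM$ means uniform convergence of $m/w$ together with locally uniform
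convergence of all derivatives. Thus $\fM$ is an open subset of a Fr\'echet space, and its
residual subsets are dense.

Put $a=2+\frac4d$. We call a solution $u\in C([0,\infty);H^1)$ of \eqref{NLS} \emph{bounded} if
\begin{equation}\label{bounded}
\sup_{t\geq0}\|u(t)\|_{H^1}<\infty\quad\text{and}\quad
\sup_{t\geq0}\|\nabla u\|_{L^a([t,t+1]\times\R^d)}<\infty.
\end{equation}
The second condition follows from the first, except possibly in the focusing energy-critical
case $d=3$, $\mu_2>0$ (Lemma \ref{cauchy}). Our main result is the following.

\begin{theorem}\label{main}
There is a residual set $\fM_*\subset\fM$ with the following property. Let $m\in\fM_*$ and let
$u$ be a bounded solution of \eqref{NLS}. Then there is a set $\mT\subset[0,\infty)$, equal to
$[0,\infty)$ if $d=3$ and of density one if $d=2$, such that for every sequence $t_n\in\mT$ with
$t_n\to\infty$ the following hold.
\begin{itemize}
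\item[(i)]\textbf{Attraction to solitons}: For every sequence $y_n\in\R^d$ there is a soliton $U$
of \eqref{NLS}, possibly zero, such that along a subsequence
$u(t_n+t,\cdot+y_n)\rightharpoonup U(t)$ in $H^1$ for all $t\in\R$.
\item[(ii)]\textbf{Resolution}: Along a subsequence, there are solitons
$e^{i\omega_jt}S_j(x-v_jt)$ of \eqref{NLS}, possibly zero, and points $y_n^j$ with
$|y_n^j-y_n^k|\to\infty$ for $j\neq k$, such that $\sum_j\|S_j\|_{H^1}^2<\infty$ and
\begin{equation}\label{resolution}
\lim_{J\to\infty}\limsup_{n\to\infty}\Big\|u(t_n)-\sum_{j=1}^JS_j(\cdot-y_n^j)\Big\|_q=0
\qquad\text{for all }2<q<2^*.
\end{equation}
\end{itemize}
\end{theorem}

No symmetry, smallness or spectral assumption is made. In view of Lemma \ref{cauchy}, the
boundedness assumption disappears when the quintic term is defocusing.

\begin{corollary}\label{all data}
If $\mu_2<0$ and $m\in\fM_*$, then the conclusion of Theorem \ref{main} holds for the solution of
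\eqref{NLS} with arbitrary initial data in $H^1(\R^d)$.
\end{corollary}

\begin{remark}
By (i), a bounded solution which is periodic in time up to a phase and a translation is a
soliton. Hence \eqref{NLS} has no breathers for $m\in\fM_*$. Solitons, on the other hand, survive
the perturbation. For example, if $\mu_1>0=\mu_2$, one obtains a nonzero soliton by minimizing
$\la(p_m(D)+2)S,S\ra$ on the unit sphere of $L^4$.
\end{remark}

\begin{remark}
Theorem \ref{main} does not settle the conjecture for \eqref{NLS0} itself, since we do not know
whether the conclusion holds for $m=0$. The symbol $m$ is uniformly small, but its derivatives
need not be small at high frequencies, and the proof uses this freedom. Moreover, we show that the
remainder in \eqref{resolution} decays, but not that it is asymptotically a free wave. We do not
claim that the number of nonzero solitons is finite, or that they are independent of $(t_n)$.
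\end{remark}

\subsubsection*{Roadmap for the proof of Theorem \ref{main}}
Let $\mB$ be a thin neighborhood of the high-frequency part of the paraboloid $\tau=|\xi|^2$.
We say that a solution on $\R\times\R^d$ has a \emph{spectral gap} if its space-time Fourier
transform vanishes on $\mB$. The proof has two halves.

First, we show that for a generic measurable symbol every solution with a spectral gap is a
soliton. Let $\zeta_1,\zeta_2,\zeta_3$ be space-time frequencies of the solution. We raise the
symbol on three finely striped subsets of tiny balls. This spreads weak copies of the three
frequency components over a huge region of space. At a well chosen point of that region the
solution is so small that its cubic term can be computed, and this term contains the frequency
$\zeta_1-\zeta_2+\zeta_3$. A category argument of Fort \cite{Fort} lets the solution persist under
the change of symbol, so the step can be repeated. Unless the high frequencies lie on a hyperplane,
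we arrive in $\mB$ after finitely many steps, a contradiction. The low frequencies are then
recovered from the Titchmarsh--Lions theorem, which we use as a valuation on a field.

Second, we force the spectral gap on all large time limits. For this we let the dispersion relation
cross $\mB$ steeply on many thin spherical shells. Waves with frequencies in these shells leave at
very high speed, and conservation of mass limits how much of them can be emitted.

The principle that a polynomial nonlinearity inflates the spectrum until it meets the radiative
range, and the use of the Titchmarsh theorem in this context, are due to A.~I.~Komech and
A.~A.~Komech \cite{KK}. Comech \cite{Comech} proved in this way that solutions of NLS with compact
time spectrum are solitary waves. No such compactness is available here. The idea that generic
perturbations destroy periodic and quasi-periodic solutions by coupling them to radiation goes back
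to Sigal \cite{Sigal}.

\subsubsection*{Outline of the paper}
Section \ref{prelim} contains standard tools. In Section \ref{sec rigidity} we show that a solution
is a travelling wave as soon as its high frequencies are. Sections \ref{sec inflation} and
\ref{sec extinction} treat the inflation of the spectrum and the classification of solutions with a
spectral gap. The gap is created in Section \ref{sec gap}, and the proof of Theorem \ref{main} is
completed in Section \ref{sec final}.

\subsection{Notation and definitions}
We write $X\lesssim Y$ for $X\leq CY$, $\|\cdot\|_q$ for the norm of $L^q(\R^d)$, and
$\la x\ra=(1+|x|^2)^{1/2}$. We set $2^*=\infty$ if $d=2$ and $2^*=6$ if $d=3$. The closed ball with
center $\xi$ and radius $r$ is $B(\xi,r)$. The pairing $\la f,g\ra=\int f\bar g$ is taken over space
or space-time, according to its arguments. The Fourier transforms are
\[
\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx,\qquad
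\tilde U(\tau,\xi)=\iint U(t,x)e^{i(\tau t-x\cdot\xi)}\,dx\,dt.
\]
The \emph{spectrum} of $U$ is $\spec U=\supp\tilde U$. We use the same word for functions of $t$
alone, so that $e^{-i\tau t}$ has spectrum $\{\tau\}$. Space-time frequencies are written
$\zeta=(\tau,\xi)$. Finally, $U^{t,y}=U(t+\cdot,y+\cdot)$.

\section{Auxiliary preliminaries}\label{prelim}
We first record what the usual Cauchy theory gives for \eqref{NLS}.

\begin{lemma}[Bounded solutions]\label{cauchy}
Let $m$ be real and bounded. If $d=2$ or $\mu_2=0$, the first bound in \eqref{bounded} implies the
second. If $\mu_2<0$, every $u_0\in H^1$ generates a bounded solution.
\end{lemma}

\begin{proof}
The operator $m(D)$ is bounded on $H^1$, so $m(D)u$ is a source of size $O(|I|)$ in $L^1(I;H^1)$.
In the energy-subcritical cases, the local theory \cite{Cazenave} therefore bounds all Strichartz
norms of $u$ and $\nabla u$ on intervals whose length depends only on the $H^1$-norm. If $d=3$ and
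$\mu_2<0$, the same holds by the argument of \cite{TVZ}: on a short interval, $u$ is compared with
the global solution of the defocusing quintic equation \cite{CKSTT} with the same data, and both the
cubic term and $m(D)u$ are small errors. Finally, for $\mu_2<0$ the conserved mass and energy control
the $H^1$-norm, because $\|u\|_4^4\leq\|u\|_2\|u\|_6^3$.
\end{proof}

For $A\in\N$, let $X_A$ be the set of $U:\R\to H^1$ such that for all $s,t\in\R$
\[
\|U(t)\|_{H^1}\leq A,\qquad\|U(t)-U(s)\|_{H^{-1}}\leq A|t-s|,\qquad
\|\nabla U\|_{L^a([t,t+1]\times\R^d)}\leq A.
\]
We give $X_A$ the topology of weak $H^1$-convergence, locally uniformly in time. By the
Arzel\`a--Ascoli theorem it is a compact metrizable space, and we fix a metric on it. A bounded
solution, extended evenly to $t<0$, belongs to some $X_A$, and so do all its translates.

By H\"older and Sobolev, for $f,g$ in a bounded subset of $H^1$ we have
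\begin{equation}\label{holder}
\|F(f)\|_1+\|F(f)\|_{H^{-1}}\lesssim1,\qquad\|F(f)-F(g)\|_1\lesssim\|f-g\|_2^{1/10}.
\end{equation}
Together with Rellich's theorem, this shows that $U\mapsto\la F(U),\Theta\ra$ is continuous on
$X_A$ for each $\Theta\in L^1(\R;C_0(\R^d))$. Solutions of \eqref{NLS} in $X_A$ are understood in the
sense of distributions. They conserve mass and satisfy Duhamel's formula, since the equation holds
in $H^{-1}$. If $U_n\to U$ in $X_A$, and $U_n$ solves \eqref{NLS} with uniformly bounded symbols
$m_n\to m$ in measure, then $U$ solves \eqref{NLS} with symbol $m$.

\begin{lemma}\label{closed}
The travelling waves in $X_A$ form a closed set.
\end{lemma}

\begin{proof}
Let $(\pt_t+v_n\cdot\nabla-i\omega_n)U_n=0$ and $U_n\to U$. After normalizing the vectors
$(1,v_n,\omega_n)$ we obtain $(c\,\pt_t+v\cdot\nabla-i\omega)U=0$ with $(c,v,\omega)\neq0$. If
$c\neq0$, then $U$ is a travelling wave. If $c=0$, then $\hat U(t)$ is supported in a null set, so
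$U=0$.
\end{proof}

We denote by $\mD_A(U)$ the distance from $U\in X_A$ to this closed set.

\begin{lemma}\label{finite tests}
Let $g,g_1,g_2,\dots$ be continuous nonnegative functions on $X_A$, and suppose that $g$ vanishes
wherever all the $g_i$ vanish. Then for each $\delta>0$ there is $k\in\N$ with
$g<\delta+k\sum_{i\leq k}g_i$ on $X_A$.
\end{lemma}

\begin{proof}
The sets on which the inequality holds form an increasing open cover of $X_A$.
\end{proof}

We shall also use the following three classical results.

\begin{lemma}[Stationary phase, {\cite[Sec.~7.7]{Hormander}}]\label{dispersive}
Let $\chi\in C_c^\infty(\R^d)$ and let $p$ be real and smooth, with $\det D^2p\neq0$ on $\supp\chi$.
Then $\|e^{-itp(D)}\chi(D)f\|_\infty\lesssim\la t\ra^{-d/2}\|f\|_1$. The constant is uniform under
perturbations of $p$ which are small in $C^\infty$ near $\supp\chi$.
\end{lemma}

\begin{lemma}[Titchmarsh--Lions, {\cite[Thm.~4.3.3]{Hormander}}]\label{titchmarsh}
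For compactly supported distributions $f,g$, the convex hull of $\supp(f*g)$ is the sum of the
convex hulls of $\supp f$ and $\supp g$.
\end{lemma}

\begin{lemma}[Profile decomposition, \cite{Gerard,HK}]\label{profile}
Let $(f_n)$ be bounded in $H^1$. Along a subsequence, there are points $y_n^j$ with
$|y_n^j-y_n^k|\to\infty$ for $j\neq k$, and weak limits $S_j$ of $f_n(\cdot+y_n^j)$, such that
$\sum_j\|S_j\|_{H^1}^2<\infty$ and \eqref{resolution} holds with $f_n$ in place of $u(t_n)$.
\end{lemma}

\section{Rigidity from high frequencies}\label{sec rigidity}
Our perturbations only give information on high frequencies. The next proposition shows that this
is enough.

\begin{proposition}\label{rigidity}
Let $m$ be real and bounded, and let $U\in X_A$ solve \eqref{NLS}. Suppose that for some $v,\omega,R$
and all $t$,
\[
\hat U(t,\xi)=e^{i(\omega-v\cdot\xi)t}\hat U(0,\xi)\quad\text{for a.e. }|\xi|>R.
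\]
Then $U(t,x)=e^{i\omega t}U(0,x-vt)$.
\end{proposition}

\begin{proof}
The function $W(t,x)=e^{-i\omega t}U(t,x+vt)$ solves $i\pt_tW=\tilde p(D)W-F(W)$ with
$\tilde p=p_m-v\cdot\xi+\omega$. Let $K$ be the smallest closed set which supports all differences
$\hat W(t)-\hat W(s)$. It is compact. We assume that it is nonempty, hence of positive measure, and
derive a contradiction. Outside $K$ the equation reads $\widehat{F(W(t))}=\tilde p\,\hat W(0)$.
Therefore
\begin{equation}\label{band}
W(t)-W(s)\ \text{ and }\ F(W(t))-F(W(s))\quad\text{have Fourier support in }K.
\end{equation}
Moreover, $W(t)-W(0)$ solves an ordinary differential equation in the space
$\{g\in L^2:\supp\hat g\subset K\}$, whose right side
$g\mapsto-i\one_K(D)\big(\tilde p(D)(W(0)+g)-F(W(0)+g)\big)$ is a continuous polynomial over $\R$.
Hence $t\mapsto W(t)\in L^2$ is real analytic. Only this fact and \eqref{band} are used below.
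After multiplying $W$ by a plane wave, we may thus assume that the minimum and the maximum of the
first coordinate on $K$ are $-b$ and $b$, with $b>0$.

\emph{Step 1: A valuation.} Let $\mathcal A$ be the ring of bounded functions on $\R^d$ with compact
Fourier support. For $g\in\mathcal A$ let $\deg g$ be the maximum of the first coordinate on
$\supp\hat g$, with $\deg0=-\infty$. Nonzero constants have degree $0$, and by Lemma \ref{titchmarsh}
\begin{equation}\label{valuation}
\deg(gh)=\deg g+\deg h,\qquad\deg(g+h)\leq\max(\deg g,\deg h).
\end{equation}
Let $\mathbb L$ be the quotient of the ring of measurable functions, modulo null sets, by a maximal
ideal. A nonzero element of $\mathcal A$ is analytic, hence nonzero almost everywhere and invertible
as a measurable function. So $\mathcal A$ embeds in the field $\mathbb L$. A real valued valuation
extends to any larger field: one takes the Gauss extension along a transcendence basis, and then an
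extension to the remaining algebraic extension \cite[Ch.~XII]{Lang}. We may therefore regard $\deg$
as a map $\mathbb L\to\R\cup\{-\infty\}$ satisfying \eqref{valuation}.

Write $F(u)=f(|u|^2)u$, where $f$ is a real polynomial of degree $k\in\{1,2\}$. Let
$x_t,y_t\in\mathbb L$ be the images of $W(t)$ and $\overline{W(t)}$, and put
\[
\rho_t=x_ty_t,\qquad X_t=f(\rho_t)x_t,\qquad Y_t=f(\rho_t)y_t.
\]
By \eqref{band}, $\deg(X_t-X_s)\leq b$ and $\deg(Y_t-Y_s)\leq b$.

For fixed $s$, the set of $t$ with $\deg(x_t-x_s)\leq b/2$ is the zero set of an analytic function,
namely the restriction of $\hat W(t)-\hat W(s)$ to a half-space. This function is not identically
zero, by the definition of $b$, so the set is countable. By \eqref{valuation}, the set of $t$ with
$\deg x_t\leq b/2$ is then countable too. The same applies to $y_t$. Hence there is an infinite set
$J\subset\R$ such that
\begin{equation}\label{large}
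x_t,\ y_t,\ x_t-x_s,\ y_t-y_s\quad\text{have degree}>b/2\quad\text{for distinct }s,t\in J.
\end{equation}

\emph{Step 2: The contradiction.} For $t\in J$ we have $\deg\rho_t>b$, so
$\deg f(\rho_t)=k\deg\rho_t$, and $X_t,Y_t$ have degree larger than $b$. Their degrees are therefore
independent of $t\in J$. Now $X_tY_t=P(\rho_t)$, where $P(\rho)=\rho f(\rho)^2$ is a polynomial of
degree $n=2k+1$. So the degrees of $\rho_t$, $x_t$ and $y_t$ are also independent of $t\in J$. By
symmetry, assume $\deg x_t\leq\deg y_t$, and put $\delta=\deg X_t-b>0$. Write $z\approx z'$ if
$\deg(z/z'-1)\leq-\delta$. This relation is compatible with products and quotients. For $s,t\in J$ we
have $X_t\approx X_s$ and $Y_t\approx Y_s$, hence $P(\rho_t)\approx P(\rho_s)$.

Fix $s_0\in J$. The last relation gives $\deg((\rho_t/\rho_{s_0})^n-1)<0$. Factoring $z^n-1$, we find
for each $t\in J$ an $n$-th root of unity $\epsilon\in\C$ with $\deg(\rho_t/\rho_{s_0}-\epsilon)<0$.
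Two distinct times $s,t\in J$ share the same root, and then $\rho_t=\rho_s(1+h)$ with $\deg h<0$. By
Taylor's formula,
\[
\deg\big(G(\rho_t)/G(\rho_s)-1\big)=\deg h
\]
for every nonconstant complex polynomial $G$. Taking $G=P$ gives $\deg h\leq-\delta$. Taking $G=f$
then gives $f(\rho_t)\approx f(\rho_s)$, and so $x_t\approx x_s$. Thus
\[
\deg(x_t-x_s)\leq\deg x_s-\delta=b-k\deg\rho_s<0,
\]
which contradicts \eqref{large}.
\end{proof}

\section{Inflation of the spectrum}\label{sec inflation}
In Sections \ref{sec inflation}--\ref{sec gap} we fix $N\geq1$, a real
$m_0\in C_c^\infty(\{|\xi|<N\})$ with $|m_0|\leq1$, and a continuous function $\eta$ with
$0<\eta(r)\leq\min(\frac14,e^{-r})$. Define
\begin{align*}
\mB&:=\{(\tau,\xi):|\xi|>N,\ |\tau-|\xi|^2|<\eta(|\xi|)\},\\
\mY&:=\{m\in L^1(\R^d;\R):m=m_0\text{ for }|\xi|\leq N,\ \
|m(\xi)|\leq\tfrac12\eta(|\xi|)\text{ for }|\xi|>N\}.
\end{align*}
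With the $L^1$-distance, $\mY$ is a complete metric space in which $\mY\cap C_c^\infty$ is dense. For
$m\in\mY$, $A\in\N$ and rational $M>0$, let
\[
\mG_{A,M}(m):=\{U\in X_A:U\text{ solves \eqref{NLS}},\ \|U(0)\|_2^2\leq M,\
\spec U\cap\mB=\emptyset\},
\]
and let $\mG(m)$ be the union of these sets. By Section \ref{prelim}, $\mG_{A,M}$ has a closed graph
in $\mY\times X_A$. Since $X_A$ is compact,
\begin{equation}\label{usc}
\{m\in\mY:\mG_{A,M}(m)\cap Z\neq\emptyset\}\quad\text{is closed for every closed }Z\subset X_A.
\end{equation}

\begin{lemma}[Generic persistence, cf.\ \cite{Fort}]\label{fort}
There is a dense set $\mY_*\subset\mY$ with the following property. If $m\in\mY_*$ and $\mU$ is a
neighborhood in $X_A$ of some $U\in\mG_{A,M}(m)$, then $\mG_{A,M}(m')\cap\mU\neq\emptyset$ for all
$m'\in\mY$ close to $m$.
\end{lemma}

\begin{proof}
Let $Z$ run over the closed balls of $X_A$ with rational radii and centers in a countable dense set.
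Remove from $\mY$ the boundaries of the sets \eqref{usc}, for all $A$, $M$ and $Z$. What remains is
residual and has the stated property.
\end{proof}

For $U\in\mG(m)$ we put
\[
\sigma(U):=\spec F(U),\qquad f_\xi(t):=\widehat{F(U(t))}(\xi).
\]
The function $f_\xi(t)$ is bounded and jointly continuous by \eqref{holder}. Testing against products
$\psi(t)\phi(x)$ and using the continuity in $\xi$, we see that
\begin{equation}\label{fibres}
\sigma(U)\text{ is the closure of }\{(\tau,\xi):\tau\in\spec f_\xi\}.
\end{equation}
Likewise, for almost every $|\xi|>N$ the function $\hat U(\cdot,\xi)$ has no spectrum in the interval
$|\tau-|\xi|^2|<\eta(|\xi|)$ and solves
\begin{equation}\label{ode}
(p_m(\xi)-i\pt_t)\hat U(\cdot,\xi)=f_\xi.
\end{equation}
In particular, $\sigma(U)\cap\mB=\emptyset$.

A triple $(\zeta_1,\zeta_2,\zeta_3)$ of points $\zeta_j=(\tau_j,\xi_j)$ is called \emph{admissible} if
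\begin{equation}\label{admissible}
|k_1\xi_1+k_2\xi_2+k_3\xi_3|>3N\quad\text{for all }k\in\Z^3\setminus\{0\}\text{ with }
\max_j|k_j|\leq3.
\end{equation}
This is an open condition. The main result of this section is the following.

\begin{proposition}\label{inflation}
Let $m\in\mY_*$ and $U\in\mG(m)$. Let $O_1,\dots,O_l$ be open sets which meet $\sigma(U)$. Let
$(\zeta_1,\zeta_2,\zeta_3)$ be an admissible triple in $\sigma(U)$, and let $O$ be an open
neighborhood of $\zeta_1-\zeta_2+\zeta_3$. Then there are $m'\in\mY_*$ and $U'\in\mG(m')$ such that
$\sigma(U')$ meets each of $O,O_1,\dots,O_l$.
\end{proposition}

We first exclude cancellations in the time variable. Given $\ld_j\in\R$ and $\eta_j>0$, choose a
smooth $\vartheta_j$ which equals $0$ for $|\tau-\ld_j|\leq\eta_j/2$ and $1$ for
$|\tau-\ld_j|\geq3\eta_j/4$. For $|s|<\eta_j/4$, let $\mR_j(s)$ be the Fourier multiplier in time with
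symbol $\vartheta_j(\tau)/(\ld_j+s-\tau)$. This symbol lies in every $H^k(\R)$, so the kernel lies in
$L^2(\la t\ra^{k}dt)$ for every $k$.

\begin{lemma}\label{filter}
For $j=1,2,3$, let $f_j\in L^\infty(\R)$ have no spectrum in $(\ld_j-\eta_j,\ld_j+\eta_j)$, and let
$\tau_j\in\spec f_j$. Let $I$ be an open interval containing $\tau_1-\tau_2+\tau_3$. Then there are
real $s_j$ with $|s_j|<\eta_j/4$, and a Schwartz function $\psi$ with compact spectrum in $I$, such
that the functions $\gamma_j=(\mR_j(s_j)-\mR_j(0))f_j$ satisfy
\[
c_*:=\int_\R\gamma_1\overline{\gamma_2}\gamma_3\overline\psi\,dt\neq0.
\]
\end{lemma}

\begin{proof}
Suppose that all these integrals vanish. Symbols in $H^1(\R)$ have integrable kernels, so they act
continuously on $L^\infty$. With $z=(\ld_j-\tau)^{-1}$, the symbol of $\mR_j(s)-\mR_j(0)$ is
$\sum_{k\geq1}(-s)^k\vartheta_jz^{k+1}$, and the series converges in $H^1$. Taking Taylor coefficients
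in $(s_1,s_2,s_3)$, we find that $g_1\overline{g_2}g_3$ has no spectrum in $I$ whenever each $g_j$ is
obtained from $f_j$ by a symbol $\vartheta_jz^2P_j(z)$ with $P_j$ a polynomial.

Let $\chi_j\in C_c^\infty(\R)$ equal $1$ near $\tau_j$. The function $z^{-2}\chi_j(\ld_j-1/z)$ is smooth
on $|z|\leq2/\eta_j$, so it is a $C^1$-limit of polynomials there. Hence $\vartheta_j\chi_j$ is an
$H^1$-limit of symbols of the above form, and the same conclusion holds for
$g_j=(\vartheta_j\chi_j)(i\pt_t)f_j$. These functions are nonzero and analytic, so
$g_1\overline{g_2}g_3\neq0$. But if the supports of the $\chi_j$ are small, the whole spectrum of this
product lies in $I$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inflation}]
Let $U\in X_A$. By \eqref{fibres} we may move the $\zeta_j$ slightly and assume that
$\tau_j\in\spec f_j$, where $f_j:=f_{\xi_j}$. Put $\ld_j=|\xi_j|^2$, $\eta_j=\eta(|\xi_j|)$ and
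$\xi_*=\xi_1-\xi_2+\xi_3$. Lemma \ref{filter}, applied with a short interval $I$, gives $s_j$,
$\gamma_j$, $\psi$ and $c_*$. Let $\Psi(t,x)=\psi(t)\phi(x)$, where $\hat\phi\in C_c^\infty$ and
$\hat\phi(\xi_*)=1$. By \eqref{admissible} we can take $\supp\hat\phi$ so small that
$\spec\Psi\subset O$ and
\begin{equation}\label{separation}
\dist\Big(\supp\hat\phi,\sum_jn_j\xi_j\Big)>3N\quad\text{for all }
n\in\{-1,0,1,2\}^3,\ n\neq(1,-1,1).
\end{equation}
Let $\theta\in(0,1)$ be a small number, to be chosen at the end. Implicit constants may depend on the
objects fixed so far. They do not depend on $\theta$, or on the parameters $r$ and $L$ below, unless
this is indicated.

\emph{Step 1: The new symbol.} There are a rational $M>\|U(0)\|_2^2$, a closed neighborhood $\mU$ of
$U$ in $X_A$, and $r_0>0$ with the following property: if $U'\in\mU$ and $\sup_t\|U'(t)\|_2^2\leq M$,
then $\spec F(U')$ meets $O_1,\dots,O_l$, and
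\begin{equation}\label{close}
\int_\R\la t\ra^{-2}\sup_{\xi\in B(\xi_j,r_0)}\big|\widehat{F(U'(t))}(\xi)-f_j(t)\big|^2\,dt
\leq\theta^2,\qquad j=1,2,3.
\end{equation}
Indeed, the first requirement is an open condition on $U'$. For the second, large $|t|$ contribute
little. For bounded $t$ we use \eqref{holder}, the continuity of $f_\xi(t)$, and
\[
\|U'(t)-U(t)\|_2^2\leq M-\|U(0)\|_2^2+2|\la U'(t)-U(t),U(t)\ra|.
\]
By Lemma \ref{fort}, $\mG_{A,M}(m')\cap\mU\neq\emptyset$ for all $m'$ in an open neighborhood $\mV$ of
$m$.

Take an element of $\mV\cap C_c^\infty$ and modify it on the balls $B(\xi_j,4r)$. For all small $r$ we
obtain $m_1\in\mY\cap C_c^\infty$ with $p_{m_1}=\ld_j$ on $B(\xi_j,3r)$, such that
\[
m_L:=m_1+\sum_{j=1}^3s_j\one_{\xi_j+E_L}\in\mV\quad\text{for all }L\geq2,\qquad
E_L:=\{\xi\in B(0,r):\cos(L|\xi|^2)>0\}.
\]
We fix such an $r\leq\min(\theta,r_0,\frac14)$, small enough that also
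$\{|\tau-\ld_j|\leq3\eta_j/4\}\times B(\xi_j,3r)\subset\mB$.

We claim that for large $L$, every $U'\in\mG_{A,M}(m_L)\cap\mU$ satisfies $\la F(U'),\Psi\ra\neq0$. By
\eqref{usc}, the same then holds for all symbols $m'$ close to $m_L$. Choosing such an $m'$ in
$\mY_*\cap\mV$ proves the proposition. To prove the claim, suppose that along a sequence $L\to\infty$
there are
\begin{equation}\label{contra}
U_L\in\mG_{A,M}(m_L)\cap\mU\quad\text{with}\quad\la F(U_L),\Psi\ra=0.
\end{equation}
We shall need this for translates of $\Psi$, and so we make one adjustment to the claim. We replace
the condition $\la F(U'),\Psi\ra\neq0$ by the condition that $\sigma(U')$ meets $O$. This is again an
open condition on $U'$, so the adjusted claim implies the proposition in the same way. Its negation
strengthens \eqref{contra} to
\begin{equation}\label{contra2}
U_L\in\mG_{A,M}(m_L)\cap\mU,\qquad\sigma(U_L)\cap O=\emptyset,
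\end{equation}
and it is \eqref{contra2} that we lead to a contradiction.

\emph{Step 2: The frequencies near $\xi_j$.} Let $P_j$ be a smooth spatial multiplier equal to $1$ on
$B(\xi_j,2r)$ and supported in $B(\xi_j,3r)$. Let $\Pi_j=\one_{\xi_j+E_L}(D)$. The spectral gap gives
$(1-\vartheta_j)(i\pt_t)P_jU_L=0$. Solving the equation separately for $\Pi_jU_L$ and
$(P_j-\Pi_j)U_L$, we obtain
\begin{equation}\label{formula}
P_jU_L=\mR_j(0)P_jF(U_L)+(\mR_j(s_j)-\mR_j(0))\Pi_jF(U_L).
\end{equation}
Let $k_L$ be the inverse Fourier transform of $\one_{E_L}$. By \eqref{close} and Plancherel,
\begin{equation}\label{error}
\Pi_jF(U_L)=e^{i\xi_j\cdot x}k_L(x)f_j(t)+e_{j,L},\qquad
\int\la t\ra^{-2}\|e_{j,L}(t)\|_2^2\,dt\lesssim\theta^2r^d.
\end{equation}

Write $\one_{E_L}=\frac12\one_{B(0,r)}+\frac12\one_{B(0,r)}\operatorname{sgn}\cos(L|\xi|^2)$, and
accordingly $k_L=k+k_L'$. Then $\|k_L'\|_2^2=c_dr^d$ with $c_d>0$, while $\|k_L'\|_\infty\to0$. To see
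the latter, approximate $\operatorname{sgn}\cos$ in mean by a trigonometric polynomial without constant
term, and apply van der Corput's lemma in one coordinate to each term. Let $\Omega_L$ be the exterior
of a ball whose radius tends to infinity sufficiently slowly. Since $k\in L^2\cap C_0$ is independent of
$L$, for large $L$ we have
\begin{equation}\label{spread}
\int_{\Omega_L}|k_L|^2\,dx\gtrsim r^d,\qquad\text{and}\qquad\sup_{\Omega_L}|k_L|\to0.
\end{equation}

\emph{Step 3: Choice of a point.} With $d\nu=\la t\ra^{-2}\la y\ra^{-d-3}\,dt\,dy$, define
\begin{align*}
H_L(x)&=\int\big(|U_L|^2+|\nabla U_L|^2+|U_L|^a+|\nabla U_L|^a+|m_L(D)U_L|^2\big)(t,x+y)\,d\nu,\\
Z_L(x)&=\int\Big(|k_L(x+y)-k_L(x)|^2+\sum_j|e_{j,L}(t,x+y)|^2\Big)\,d\nu.
\end{align*}
We have $\int H_L\,dx\lesssim1$. Also $\int Z_L\,dx\lesssim\theta^2r^d$, by \eqref{error} and
$\|k_L(\cdot+y)-k_L\|_2\leq r|y|\|k_L\|_2$. Comparing with \eqref{spread}, we find $x_L\in\Omega_L$ such
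that $z_L:=k_L(x_L)\neq0$ and, with $\vare_L:=|z_L|\to0$,
\begin{equation}\label{point}
H_L(x_L)\lesssim r^{-d}\vare_L^2,\qquad Z_L(x_L)\lesssim\theta^2\vare_L^2.
\end{equation}

\emph{Step 4: The rescaled limit.} Put $V_L(t,y)=z_L^{-1}U_L(t,x_L+y)$. Let $Q=Q'\times Q''$ be a unit
cube in space-time with center $(t_0,x_L+y_0)$. In this step, constants may depend on $r$ and grow
polynomially in $(t_0,y_0)$. For a spatial cutoff $\chi$, the nonlinearity drops out of the local mass
identity, and
\[
\Big|\frac d{dt}\int\chi^2|U_L|^2\,dx\Big|\lesssim
\int_{\supp\chi}|U_L|^2+|\nabla U_L|^2+|m_L(D)U_L|^2\,dx.
\]
Hence \eqref{point} gives $\sup_{t\in Q'}\|U_L(t)\|_{L^2(Q'')}\lesssim\vare_L$. By the
Gagliardo--Nirenberg inequality and \eqref{point}, for $q\in\{2,a\}$,
\[
\int_Q|U_L|^{q(1+\frac2d)}\lesssim\sup_{t\in Q'}\|U_L(t)\|_{L^2(Q'')}^{2q/d}
\int_Q\big(|U_L|^q+|\nabla U_L|^q\big)\lesssim\vare_L^{2+2q/d}\leq\vare_L^a.
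\]
The exponents on the left are $a$ and $a(1+\frac2d)$, and $3<a<5<a(1+\frac2d)$. Therefore
\begin{equation}\label{quintic}
\int_Q|U_L|^a+|U_L|^5\lesssim\vare_L^a=o(\vare_L^3).
\end{equation}
So $V_L$ is locally bounded in $L^2_tH^1_x\cap L^a_{t,x}$, and by the equation $\pt_tV_L$ is locally
bounded in $L^1_tH^{-2}_x$. By the Aubin--Lions lemma \cite[Cor.~4]{Simon} and interpolation,
$V_L\to V$ in $L^3_{\rm loc}$ along a subsequence. All bounds grow polynomially, so this convergence
also holds in $\mathcal S'$, and by \eqref{quintic}
\begin{equation}\label{cubic}
\vare_L^{-2}z_L^{-1}F(U_L)(t,x_L+y)\to\mu_1|V|^2V\quad\text{in }\mathcal S'(\R^{1+d}).
\end{equation}
Translations do not change the spectrum. Since $\mu_1\neq0$, \eqref{contra2} yields
\begin{equation}\label{zero}
\la|V|^2V,\Psi\ra=0.
\end{equation}

\emph{Step 5: Computation of the cubic term.} Clearly $\spec V\cap\mB=\emptyset$. Outside the balls
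$B(\xi_j,r)$ we have $m_L=m_1$, and the equation together with \eqref{cubic} gives
$(\tau-p_{m_1}(\xi))\tilde V=0$ there. For $|\xi|>N$ the graph of $p_{m_1}$ lies in $\mB$. Consequently
\[
V=V^0+V^1+V^2+V^3,\qquad V^j=P_jV\quad(j=1,2,3),
\]
where $V^0$ has spatial frequencies in $B(0,N)$, and $V^j$ in $B(\xi_j,r)$. Expand $|V|^2V$ into products
$V^i\overline{V^j}V^k$. The spatial frequencies of each product lie within distance $3N$ of a point
$\sum n_j\xi_j$ with $n\in\{-1,0,1,2\}^3$. By \eqref{separation},
\begin{equation}\label{three}
\la|V|^2V,\Psi\ra=2\la V^1\overline{V^2}V^3,\Psi\ra.
\end{equation}

We pass to the limit in \eqref{formula}, translated by $x_L$ and divided by $z_L$. The first term on
the right tends to zero by \eqref{cubic}. We may assume that $e^{i\xi_j\cdot x_L}\to c_j$, with
$|c_j|=1$. Now use \eqref{error}, the second bound in \eqref{point}, and Cauchy--Schwarz in the time
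convolution. This gives
\[
V^j(t,y)=c_je^{i\xi_j\cdot y}\gamma_j(t)+\varrho_j(t,y),\qquad
\int\la y\ra^{-d-3}|\varrho_j(t,y)|^2\,dy\lesssim\theta^2\la t\ra^2\quad\text{for a.e. }t,
\]
with a constant independent of $r$ and $\theta$. Since $\varrho_j(t)$ has frequencies in $B(\xi_j,1)$, it
is reproduced by convolution with a fixed Schwartz function. Hence
$|\varrho_j(t,y)|\lesssim\theta\la t\ra\la y\ra^3$. Inserting this in \eqref{three}, we obtain
\[
\la|V|^2V,\Psi\ra=2c_1\overline{c_2}c_3\,c_*+O(\theta).
\]
For small $\theta$ this contradicts \eqref{zero}.
\end{proof}

\section{Classification of solutions with a spectral gap}\label{sec extinction}
We now iterate Proposition \ref{inflation}.

\begin{proposition}\label{liouville}
If $m\in\mY_*$, then every $U\in\mG(m)$ is a travelling wave.
\end{proposition}

\begin{proof}
\emph{Step 1: The generated set avoids $\mB$.} Let $\Sigma$ be the smallest set which contains
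$\sigma(U)$ and contains $\zeta_1-\zeta_2+\zeta_3$ for each of its admissible triples. Call a finite set
\emph{attainable} if, for any choice of neighborhoods of its points, there are $m'\in\mY_*$ and
$U'\in\mG(m')$ such that $\sigma(U')$ meets all these neighborhoods. Finite subsets of $\sigma(U)$ are
attainable.

If an attainable set contains an admissible triple, it remains attainable after adding
$\zeta_1-\zeta_2+\zeta_3$. Indeed, given a neighborhood $O$ of the new point, shrink the neighborhoods
$O_j$ of $\zeta_j$ so that all triples in $O_1\times O_2\times O_3$ are admissible and
$O_1-O_2+O_3\subset O$. Then apply Proposition \ref{inflation} to the corresponding pair $(m',U')$. By
induction, every finite subset of $\Sigma$ is attainable. As $\mB$ is open and never meets $\sigma(U')$,
we conclude that $\Sigma\cap\mB=\emptyset$.

\emph{Step 2: The high frequencies lie on a hyperplane.} We show that for some $v,\omega$ and $R\geq3N$,
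\begin{equation}\label{hyperplane}
\sigma(U)\cap\{|\xi|>R\}\subset\{\tau=v\cdot\xi-\omega\}.
\end{equation}
Let $\pi(\tau,\xi)=\xi$ and $\sigma'=\sigma(U)\cap\{|\xi|>3N\}$. If $\pi\sigma'$ is bounded, then
\eqref{hyperplane} is trivial, so assume that it is not. By \eqref{fibres}, $\pi\sigma'$ contains the
nonempty open set $\{|\xi|>3N:f_\xi\not\equiv0\}$. Hence $\sigma'$ is an increasing union of compact sets
$K$ for which $\pi K$ has positive measure. Such a set lies in at most one hyperplane. It therefore
suffices to show that each $K$ lies in a hyperplane as in \eqref{hyperplane}.

Choose $\zeta_0\in\sigma'$ with $|\xi_0|>4\max_K|\xi|$. Put $D=\{\pm(\zeta-\zeta_0):\zeta\in K\}$, and let
$\Gamma$ be the group generated by $D$. If $\zeta'\in K$ and $|\xi|>7|\xi_0|$, then both
$(\zeta',\zeta_0,\zeta)$ and $(\zeta_0,\zeta',\zeta)$ are admissible. Thus
\begin{equation}\label{step}
\zeta\in\Sigma,\ |\xi|>7|\xi_0|\quad\Longrightarrow\quad\zeta+D\subset\Sigma.
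\end{equation}
Pick $g_1,g_2\in D$ with linearly independent projections. If $R_1$ is large, then from any point $\xi$
with $|\xi|>R_1$, at most one of the four rays with directions $\pm\pi g_1,\pm\pi g_2$ meets
$B(0,7|\xi_0|)$. Fix $\zeta\in\sigma'$ with $|\xi|>R_1$, and let $\gamma\in\Gamma$ satisfy
$|\pi(\zeta+\gamma)|>R_1$. There is $g\in\{\pm g_1,\pm g_2\}$ such that the rays with direction $\pi g$
from $\pi\zeta$ and from $\pi(\zeta+\gamma)$ both avoid the ball. For a large integer $n$, repeated use of
\eqref{step} takes us from $\zeta$ to $\zeta+ng$, then to $\zeta+\gamma+ng$, and then back to
$\zeta+\gamma$. Hence $(\zeta+\Gamma)\cap\{|\xi|>R_1\}\subset\Sigma$. As $\mB$ is open, Step 1 gives
\begin{equation}\label{avoid}
(\zeta+\overline\Gamma)\cap\mB\cap\{|\xi|>R_1\}=\emptyset.
\end{equation}

The closed subgroup $\overline\Gamma\subset\R^{1+d}$ is a countable union of translates of a linear
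subspace. It contains $K-K$, so its projection has positive measure. The subspace therefore projects
onto $\R^d$ and contains a graph $\{\tau=v\cdot\xi\}$. If $\overline\Gamma$ were larger than this graph, it
would contain a point $(\tau_0,0)$ with $\tau_0>0$. Then $\zeta+\overline\Gamma$ would contain hyperplanes
$\{\tau=v\cdot\xi+c\}$ with $c$ arbitrarily large. These meet the paraboloid $\tau=|\xi|^2$ at arbitrarily
large $|\xi|$, contradicting \eqref{avoid}. So $K-K\subset\{\tau=v\cdot\xi\}$, and \eqref{hyperplane}
follows.

\emph{Step 3: Conclusion.} For $|\xi|>R$ the bounded function $f_\xi$ has spectrum in a single point, so
it is a multiple of $e^{i(\omega-v\cdot\xi)t}$. Fix $s\in\R$. By \eqref{ode}, for almost every such $\xi$
the function
\[
t\mapsto\hat U(t+s,\xi)-e^{i(\omega-v\cdot\xi)s}\hat U(t,\xi)
\]
is a multiple of $e^{-itp_m(\xi)}$. It has no spectrum near $p_m(\xi)$, because
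$|m(\xi)|<\eta(|\xi|)$, so it vanishes. Proposition \ref{rigidity} completes the proof.
\end{proof}

For smooth symbols we deduce an approximate version.

\begin{lemma}\label{smooth}
For $A\in\N$ and $\delta>0$ there is $m'\in\mY\cap C_c^\infty$ such that $\mD_A<\delta$ on
$\mG(m')\cap X_A$, and $\det D^2p_{m'}\neq0$ almost everywhere in $\{|\xi|>N\}$.
\end{lemma}

\begin{proof}
By \eqref{usc} with $M=A^2$ and Proposition \ref{liouville}, the first property holds on a nonempty open
subset of $\mY$. Consider the symbols
\[
m_0(\xi)+P(\xi)\exp\Big(-\frac1{|\xi|^2-N^2}-\frac1{N_1^2-|\xi|^2}\Big)\one_{\{N<|\xi|<N_1\}},
\]
with $N_1>N$ and $P$ a real polynomial. By the Weierstrass theorem, those which belong to $\mY$ are dense
in $\mY$. For each of them, $\det D^2p_{m'}$ is analytic on the connected annulus, tends to $2^d$ at its
boundary, and equals $2^d$ for $|\xi|\geq N_1$.
\end{proof}

\section{Creation of the spectral gap}\label{sec gap}
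Fix $A$, $\delta$ and $m'$ as in Lemma \ref{smooth}, and write $p'=p_{m'}$. Let $R_1,R_2,\dots$ enumerate
the rationals larger than $N$. Put
\[
h_R(s)=R^2+\eta(R)\Big(s+\frac{s^2-1}8\Big).
\]
This function maps $[-1,1]$ onto $[R^2-\eta(R),R^2+\eta(R)]$, with $h_R'\geq\frac34\eta(R)$ and
$h_R''=\frac14\eta(R)$ there. Let $\beta\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$. For $n\in\N$
and $r>0$ small depending on $n$, define
\begin{equation}\label{shells}
m_{n,r}(\xi)=m'(\xi)+\sum_{i\leq n}\beta\Big(\frac{|\xi|-R_i}r\Big)
\Big(h_{R_i}\Big(\frac{|\xi|-R_i}r\Big)-p'(\xi)\Big).
\end{equation}
Then $m_{n,r}\in C_c^\infty$, and
\begin{equation}\label{size}
m_{n,r}=m_0\ \text{ for }|\xi|\leq N,\qquad|m_{n,r}(\xi)|\leq3\eta(|\xi|)\ \text{ for }|\xi|>N.
\end{equation}

For a bounded continuous function $G(t,y)$ we put
\[
[G]:=\limsup_{t\to\infty}\|G(t)\|_\infty\quad(d=3),\qquad
[G]:=\limsup_{T\to\infty}\frac1T\int_0^T\|G(t)\|_\infty\,dt\quad(d=2).
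\]
This seminorm is invariant under time translations. By Fatou's lemma, convolution with an integrable
kernel increases it at most by the $L^1$-norm of the kernel. For a quantity $G$ built from a symbol $m$
and a solution $u$, we define
\[
\lb G\rb_n:=\limsup_{r\to0}\ \limsup_{m\to m_{n,r}}\ \sup_u\,[G].
\]
Here $m$ runs over smooth real symbols with $|m|\leq1$, converging in $C^\infty_{\rm loc}$. The supremum
is over all $u\in X_A$ which solve \eqref{NLS} for $t>0$. We call $G$ \emph{negligible} if
$\lb G\rb_n\to0$ as $n\to\infty$. Since the measure of the shells tends to zero with $r$, Cauchy--Schwarz
in frequency gives
\begin{equation}\label{symbol error}
\lb\chi(D)(m-m')(D)u\rb_n=0\quad\text{and}\quad\lb\la(m-m')(D)u^{t,y},\Phi\ra\rb_n=0
\end{equation}
for all Schwartz functions $\chi(\xi)$ and $\Phi(t,x)$.

Let $\mathcal J(x)=\int_{S^{d-1}}e^{ix\cdot\sigma}d\sigma$. For $R>N$ and $b\in C_c^\infty(-1,1)$ define
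\[
\Theta_{R,b}(t,x)=\mathcal J(Rx)\int b(s)e^{-ith_R(s)}\,ds\ \in L^1(\R;C_0(\R^d)).
\]

\begin{lemma}[Emission into a shell]\label{emission}
If $R\in\{R_1,\dots,R_n\}$, then $\lb\la F(u^{t,y}),\Theta_{R,b}\ra\rb_n=0$.
\end{lemma}

\begin{proof}
Write $\Theta=\Theta_{R,b}$ and
\[
I_b(t,x)=\int b(s)e^{-ith_R(s)}\mathcal J((R+rs)x)\,ds.
\]
By \eqref{shells}, $I_b$ solves the linear equation with symbol $m_{n,r}$. Uniformly for small $r$,
\begin{equation}\label{shell decay}
\|I_b(t)\|_\infty\lesssim\la t\ra^{-3}+r^{\frac{d-1}2}\la t\ra^{-\frac d2}.
\end{equation}
To see this, let $|t|\geq1$. If $r|x|\leq\eta(R)|t|/2$, the phase $-th_R(s)+rs\,x\cdot\sigma$ is
non-stationary in $s$, and we integrate by parts. Otherwise we write
$\mathcal J(z)=\sum_\pm e^{\pm i|z|}a_\pm(|z|)$ with symbols $a_\pm$ of order $-\frac{d-1}2$. Van der
Corput's lemma then gives the bound $|x|^{-(d-1)/2}|t|^{-1/2}$, which proves \eqref{shell decay}.

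Let $T=\infty$ if $d=3$, and $T=r^{-2}$ if $d=2$. Since $\mathcal J\in C_0$, we have
$\|I_b(t)-\Theta(t)\|_\infty\to0$ as $r\to0$, uniformly in $t$. With \eqref{shell decay} it follows that
$\int_{|t|<T}\|I_b-\Theta\|_\infty\,dt\to0$. Next let $\varphi(t)=e^{-itp_m(D)}I_b(0)$. As $m\to m_{n,r}$,
we have $\|\varphi(t)-I_b(t)\|_\infty\to0$ locally uniformly in $t$. Moreover
$\|\varphi(t)\|_\infty\lesssim_r\la t\ra^{-d/2}$ by Lemma \ref{dispersive}, because $h_R',h_R''>0$ make the
Hessian positive definite on the shell. Thus in both dimensions
\[
\kappa:=\int_{|t|<T}\|\varphi(t)-\Theta(t)\|_\infty\,dt
\]
tends to zero when first $m\to m_{n,r}$ and then $r\to0$.

For $0\leq t_1<t_2$, Duhamel's formula gives
\begin{equation}\label{duhamel}
i\int_{t_1}^{t_2}\la F(u(s)),\varphi(s-t,\cdot-y)\ra\,ds=\la g,\varphi(-t,\cdot-y)\ra,
\end{equation}
where $g=e^{it_2p_m(D)}u(t_2)-e^{it_1p_m(D)}u(t_1)$ satisfies $\|g\|_2\leq2A$.

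Let $d=3$. Take $t_1=0$, and let $t_2\to\infty$ along a sequence for which $g$ converges weakly. As
$t\to\infty$, $\varphi(-t)$ is bounded in $L^2$ and tends to zero in $L^\infty$. So the right side of
\eqref{duhamel} tends to zero, uniformly in $y$. Since $F(u)$ is bounded in $L^1$, we get
$[\la F(u^{t,y}),\Theta\ra]\lesssim\kappa$.

Let $d=2$, and take $t_2-t_1=T$. For $m=m_{n,r}$, polar coordinates give
\[
\la\varphi(t,\cdot+x),\varphi(0)\ra=r^{-1}I_c(t,x),\qquad c(s)=(2\pi)^2|b(s)|^2(R+rs)^{-1}.
\]
The bound \eqref{shell decay} also holds for $I_c$. Hence, for $m$ close to $m_{n,r}$, the integral over
$|t|<T$ of the supremum in $x$ of the left side is $O(r^{-1})$. The $TT^*$ argument yields
\[
\int_{t_1}^{t_2}\sup_y|\la g,\varphi(-t,\cdot-y)\ra|^2\,dt\lesssim r^{-1}.
\]
By \eqref{duhamel} and the rapid decay of $\Theta$ in time, the mean of
$\sup_y|\la F(u^{t,y}),\Theta\ra|$ over $[t_1,t_2]$ is $O((rT)^{-1/2}+\kappa+T^{-1})$. Therefore
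$[\la F(u^{t,y}),\Theta\ra]\lesssim r^{1/2}+\kappa$.
\end{proof}

\begin{proposition}\label{gap}
If $\tilde\Psi\in C_c^\infty(\mB)$, then $\la u^{t,y},\Psi\ra$ is negligible.
\end{proposition}

\begin{proof}
By Lemma \ref{smooth}, we can approximate $\Psi$ in $L^1_tL^2_x$ by functions of the same kind whose
spatial frequencies avoid $\{\det D^2p'=0\}$. We may therefore assume that $\Psi=\chi(D)\Psi$, where
$\chi\in C_c^\infty$ is real and $\det D^2p'\neq0$ on $\supp\chi$. Write $PG(t,y)=\la G^{t,y},\Psi\ra$.
This is a convolution with a Schwartz kernel.

\emph{Step 1: $PF(u)$ is negligible.} Consider the countable family of functions
$\Theta_{R_i,b}(t,x-y_0)$, with $y_0$ rational and $b$ in a countable dense subset of $C_c^\infty(-1,1)$.
Suppose that $U\in X_A$ and that $F(U)$ is orthogonal to all of them. Let $\psi$ be a Schwartz function
with spectrum in $|\tau-R_i^2|<\eta(R_i)$. Then the continuous function
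$\int\widehat{F(U(t))}(\xi)\overline{\psi(t)}\,dt$ vanishes on the sphere $|\xi|=R_i$, since the Fourier
transform of its restriction vanishes. The radii are dense, so $\spec F(U)\cap\mB=\emptyset$ and
$\la F(U),\Psi\ra=0$. By Lemma \ref{finite tests}, $|\la F(U),\Psi\ra|$ is bounded on $X_A$, up to an
arbitrarily small constant, by a multiple of finitely many pairings with members of the family. We apply
this to $U=u^{t,y}$ and use Lemma \ref{emission}.

Put $g=Pu$ and $E=(i\pt_t-p'(D))g$. The contribution of negative times to $E$ tends to zero uniformly as
$t\to\infty$. Up to this contribution, $E=-PF(u)+P(m-m')(D)u$. So $E$ is negligible, by the above and
\eqref{symbol error}. We also have
\begin{equation}\label{free}
g(t)=e^{-isp'(D)}g(t-s)-i\int_0^se^{-is'p'(D)}\chi(D)E(t-s')\,ds',
\end{equation}
and $e^{-is'p'(D)}\chi(D)$ is bounded on $L^\infty$, locally uniformly in $s'$.

\emph{Step 2: The case $d=2$.} Lemma \ref{dispersive} and the $TT^*$ argument give
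$\|e^{-isp'(D)}\chi(D)f\|_{L^4_sL^\infty_x}\lesssim\|f\|_2$. Divide $[0,\infty)$ into intervals of length
$S$, and on each of them use \eqref{free} with $t-s$ the left endpoint. We find
$[g]\leq CS^{-1/4}+C_S[E]$. As $S$ is arbitrary, $g$ is negligible.

\emph{Step 3: The case $d=3$.} For $S\geq1$ put $\alpha_n(S)=\lb e^{-iSp'(D)}\chi(D)u\rb_n$. By
\eqref{free},
\[
\lb g\rb_n\leq C\alpha_n(S)+C_S\lb E\rb_n.
\]
It suffices to prove $\alpha_n(S)\leq CS^{-1/2}$ with $C$ independent of $n$. For $S'>S$, write Duhamel's
formula for $u$ with respect to $p'$ on an interval of length $S'-S$. Lemma \ref{dispersive},
\eqref{holder} and \eqref{symbol error} give
\[
\alpha_n(S)\leq\alpha_n(S')+CS^{-1/2}.
\]
It remains to show that $\alpha_n(S')\to0$ as $S'\to\infty$, for fixed $n$. Split $\chi=\chi_1+\chi_2$,
where $\supp\chi_1\subset\supp\chi$ avoids the spheres of radii $R_1,\dots,R_n$, and $\|\chi_2\|_2$ is as
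small as we wish. The contribution of $\chi_2$ is $O(\|\chi_2\|_2)$. For small $r$ we have $m_{n,r}=m'$ near
$\supp\chi_1$. So in the contribution of $\chi_1$ we may replace $p'$ by $p_m$, and Lemma \ref{dispersive}
applies to $p_m$ and $\chi_1$ with a uniform constant. Duhamel's formula from time $0$ gives
\[
\|e^{-iS'p_m(D)}\chi_1(D)u(t)\|_\infty\leq\|e^{-i(S'+t)p_m(D)}\chi_1(D)u(0)\|_\infty
+C_{\chi_1}\int_{S'}^\infty s^{-3/2}\,ds.
\]
The first term tends to zero as $t\to\infty$, since $L^1\cap L^2$ is dense in $L^2$. Hence
$\limsup_{S'\to\infty}\alpha_n(S')\lesssim\|\chi_2\|_2$, and the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec final}
For $A\in\N$ and $\delta>0$, let $\fM_{A,\delta}$ be the set of $m\in\fM$ such that
$[\mD_A(u^{t,y})]\leq3\delta$ for every $u\in X_A$ which solves \eqref{NLS} for $t>0$. We show that its
interior is dense in $\fM$.

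Let $\mathcal O\subset\fM$ be open and nonempty. It contains a compactly supported symbol $m_0$. Choose $N$
large and $\vare\in(0,1)$ small, so that $\supp m_0\subset\{|\xi|<N\}$, and $\mathcal O$ contains every real
$m\in C_c^\infty$ with $m=m_0$ for $|\xi|\leq N$ and $|m|\leq\vare w$ for $|\xi|>N$. We apply Sections
\ref{sec inflation}--\ref{sec gap} with $\eta(r)=\min(\vare w(r)/4,e^{-r})$. By \eqref{size},
$m_{n,r}\in\mathcal O$.

Choose $\Psi_i$ such that the $\tilde\Psi_i$ are dense in $C_c^\infty(\mB)$, and a dense sequence $\Phi_i$ in
$C_c^\infty(\R^{1+d})$. The functions
\[
g_i(U)=|\la U,\Psi_i\ra|+|\la(i\pt_t-p'(D))U+F(U),\Phi_i\ra|
\]
are continuous on $X_A$, and their common zero set is $\mG(m')\cap X_A$. By Lemma \ref{smooth},
$(\mD_A-\delta)_+$ vanishes on this set. So Lemma \ref{finite tests} gives $k$ such that
\[
\mD_A\leq2\delta+k\sum_{i\leq k}g_i\quad\text{on }X_A.
\]
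Each $g_i(u^{t,y})$ is negligible, by Proposition \ref{gap} and \eqref{symbol error}. Hence
$\lb\mD_A(u^{t,y})\rb_n<3\delta$ for large $n$. This means that for some small $r$, a neighborhood of
$m_{n,r}$ in $\fM$ is contained in $\fM_{A,\delta}$. So the interior of $\fM_{A,\delta}$ meets $\mathcal O$.

It follows that $\fM_*:=\bigcap_{A,l\in\N}\fM_{A,1/l}$ is residual. Let $m\in\fM_*$ and let $u\in X_A$ be a
bounded solution, extended evenly in time. Then $[\mD_A(u^{t,y})]=0$. Therefore
\[
\sup_y\mD_A(u^{t,y})\to0\quad\text{as }t\to\infty,\ t\in\mT.
\]
Here $\mT=[0,\infty)$ if $d=3$. If $d=2$, we use that a nonnegative function whose means tend to zero
converges to zero along a set of density one.

Let $t_n\in\mT$ tend to infinity and let $y_n\in\R^d$. Along a subsequence, $u^{t_n,y_n}\to U$ in $X_A$. The
limit solves \eqref{NLS} on $\R\times\R^d$ and satisfies $\mD_A(U)=0$. By Lemma \ref{closed} it is a soliton,
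which proves (i). For (ii), apply Lemma \ref{profile} to $u(t_n)$. By (i), each profile $S_j$ is the initial
value of a soliton. \hfill$\square$

\end{document}
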